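\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\db}{\bar\partial}
\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\OO}{\mathcal O}

\begin{document}
\title{\bf The Bergman kernel and uniform estimates for the canonical solution of $\db$ on analytic polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every nondegenerate analytic polyhedron in $\C^n$, we prove that the canonical solution of $\db u=f$ satisfies $L^p$ estimates for all $1\le p\le\infty$. The case $p=\infty$ settles the analogue of Kerzman's problem for the canonical solution on these domains. The main step is to show that the Bergman kernel is a H\"older continuous function times a product of Bergman kernels of the disc.
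\end{abstract}

\section{Introduction}

This paper concerns the canonical solution of the $\db$-equation on domains that are products locally, but need not be products globally. Let $F_1,\dots,F_N$ be holomorphic on an open set $U\subset\C^n$, $n\ge2$. We call
$$
\Omega:=\{z\in U:\ |F_j(z)|<1,\ j=1,\dots,N\}
$$
a \emph{nondegenerate analytic polyhedron} if $\{z\in U:\max_j|F_j(z)|\le1\}$ is compact and, at each point of this set, the differentials $dF_j$ with $|F_j|=1$ are linearly independent over $\C$. Denote by $K$ the Bergman kernel of $\Omega$, and by $\PP u(z)=\int_\Omega K(z,\zeta)u(\zeta)\,dV(\zeta)$ the Bergman projection.

\begin{theorem}\label{main}
Let $\Omega$ be a nondegenerate analytic polyhedron and let $1\le p\le\infty$. For every $\db$-closed $(0,1)$ form $f$ with coefficients in $L^p(\Omega)$, there is exactly one $u\in L^p(\Omega)$ with $\db u=f$ and $\PP u=0$. It satisfies
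$$
\|u\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)},
$$
where $C$ depends only on $\Omega$ and $p$.
\end{theorem}

We shall see that $K(z,\cdot)$ is bounded for each $z$, so that $\PP u$ is defined for all $u\in L^1(\Omega)$. When $f$ is square integrable, $u$ is the solution of least $L^2$ norm, that is, the canonical solution. Bounded data need not have any bounded solution on a pseudoconvex domain. This was shown by Sibony \cite{Sib}, and recently for domains of finite type by Du \cite{Du}. Even when a bounded solution exists, boundedness of the canonical one is a further question, because $\PP$ does not preserve $L^\infty$. On smoothly bounded strictly pseudoconvex domains the answer is affirmative; see Greiner and Stein \cite{GS} and Lieb and Range \cite{LR}.

\medskip

Kerzman \cite{Ker71} asked whether uniform estimates hold on the polydisc. Landucci \cite{Lan} and Bertrams \cite{Ber} estimated the canonical solution there for regular data, and Fassina and Pan \cite{FP} estimated a non-canonical solution on products of planar domains. Dong, Pan and Zhang \cite{DPZ} treated the canonical solution on products of $C^2$ planar domains for continuous data, and Yuan \cite{Yuan} and Li \cite{Li} reached bounded data. For analytic polyhedra, uniform estimates for solutions given by integral formulas go back to Henkin \cite{Hen}; see also Sergeev and Henkin \cite{SH}, Frumin \cite{Fru} and, in dimension two, \cite{Ber}. To our knowledge, neither a uniform estimate for the canonical solution nor the $L^p$ boundedness of $\PP$ was known on general nondegenerate polyhedra.

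\medskip

Theorem \ref{main} does not follow from the product case by localization. Each face $\{|F_j|=1\}$ is foliated by complex hypersurfaces, and the Bergman kernel can be singular at distant points of the same leaf. Its leading coefficient depends on the whole leaf, and the leaves vary along the face. The following theorem describes these singularities up to every edge and vertex. It is a first order counterpart, for polyhedra, of Fefferman's expansion \cite{Fef}.

\begin{theorem}\label{kernel}
Let $\Omega$ be a nondegenerate analytic polyhedron. Then
\begin{equation}\label{A}
K(z,\zeta)=\frac{A(z,\zeta)}{\prod_{j=1}^N\big(1-F_j(z)\overline{F_j(\zeta)}\big)^2},
\end{equation}
where $A$ is H\"older continuous on $\bar\Omega\times\bar\Omega$ with exponent $\alpha=1/(4n+3)$, and $A(z,z)>0$ for all $z\in\bar\Omega$.
\end{theorem}

No attempt is made to optimize $\alpha$. To prove Theorem \ref{kernel} we work with one face at a time. As in Berndtsson \cite{Be09}, we regard the Bergman spaces of the level sets of $F_j$ as the fibers of a Hilbert bundle. Near the face, $\PP$ is then governed by a Dirichlet problem in one complex variable. The resulting estimate is crude in the directions normal to the other faces, but it improves without limit as one differentiates. A geometric mean of these estimates therefore decays in all normal directions at once. Once \eqref{A} is known, we split the product of disc kernels and integrate each piece by parts in one suitably chosen variable. This device comes from the work on product domains \cite{Hen, Lan, FP, DPZ}; we use a dyadic form of it that allows a H\"older coefficient.

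\medskip

Section 2 describes the Bergman space near one face. Section 3 estimates the derivatives of the Bergman kernel and proves Theorem \ref{kernel}. Section 4 contains the proof of Theorem \ref{main}, followed by the $L^p$ boundedness of $\PP$ (Corollary \ref{Lp}). The existence of some solution in $L^p$, which that proof needs, is derived from the product case in Appendix \ref{App}.

\section{The Bergman space near one face}

Let $\D$ be the unit disc, $D(a,r)$ the disc with center $a$ and radius $r$, and $A^p$ the space of holomorphic functions in $L^p$. For $z,\zeta\in\Omega$ put
$$
\delta_j(z):=1-|F_j(z)|,\qquad \delta(z):=\prod_{j=1}^N\delta_j(z),\qquad d_j=d_j(z,\zeta):=\big|1-F_j(z)\overline{F_j(\zeta)}\big|.
$$
Note that $\max\{\delta_j(z),\delta_j(\zeta)\}\le d_j\le2$.

Replace $U$ by a relatively compact neighborhood of $\{\max_j|F_j|\le1\}$. At a point of this compact set, let $J$ be the set of indices with $|F_j|=1$. The functions $w_j:=F_j$, $j\in J$, can be completed to holomorphic coordinates $(w,x)$. By a \emph{chart} we mean a coordinate polydisc $Q\Subset U$ about the point, so small that the coordinates extend past $\bar Q$ and that on $\bar Q$ we have $|w_j|>1/2$ for $j\in J$ and $|F_i|<1$ for $i\notin J$. Then
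$$
Q\cap\Omega=\{(w,x)\in Q:\ |w_j|<1 \text{ for } j\in J\},
$$
and in particular $\bar\Omega=\{\max_j|F_j|\le1\}$. For $z\in Q\cap\Omega$ and $i\notin J$, both $\delta_i(z)$ and $d_i(z,\zeta)$ are comparable to $1$. We write $\partial_j:=\partial/\partial w_j$ for $j\in J$.

Fix finitely many charts $Q$ whose concentric halves cover $\bar\Omega$. For $r_0>1$ close to $1$, the halves also cover the closure of
$$
\Omega^*:=\{z\in U:\max_j|F_j(z)|<r_0\}\Subset U.
$$
Let $\{\chi_Q\}$ be a smooth partition of unity on $\overline{\Omega^*}$ subordinate to the halves. An estimate stated ``in a chart'' is meant on $Q'\cap\Omega$ for every concentric polydisc $Q'\Subset Q$. The positive constants $C$ and $c$ may depend on $Q'$ and on the orders of the derivatives involved, and may change from line to line.

For $z$ in a chart, let $B(z)\subset\Omega$ be the coordinate polydisc centered at $z$ with radius $c\,\delta_j(z)$ in $w_j$ and radius $c$ in the $x$ variables. Its volume is comparable to $\delta(z)^2$. On $B(z)$, every $\delta_i$ and every $d_i(\cdot,\zeta)$ is comparable to its value at $z$. Thus holomorphic functions satisfy
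\begin{equation}\label{mean}
|h(z)|\le \frac{C}{\delta(z)}\|h\|_{L^2(B(z))},\qquad\text{and consequently}\qquad |K(z,\zeta)|\le\frac{C}{\delta(z)\delta(\zeta)}.
\end{equation}
By Cauchy's estimates on $B(z)$, a bound for a holomorphic function by a product of powers of the $\delta_i$ and $d_i$ remains true after applying $\delta_j\partial_j$. We shall use this freely.

\medskip

Two $L^2$ theorems on a bounded pseudoconvex open set $D$ will be needed. By H\"ormander's theorem \cite{Hor}, every closed $(0,1)$ form $g\in L^2(D)$ equals $\db G$ for some $G$ with $\|G\|_2\le C_D\|g\|_2$. The Ohsawa--Takegoshi theorem \cite{OT}, in the form given in \cite{Dem}, states the following. If $\Phi$ is holomorphic on $D$, $|\Phi|\le1$, and $d\Phi\ne0$ on $X=\{\Phi=0\}$, then every holomorphic $h$ on $X$ with $\int_X|h|^2|d\Phi|^{-2}<\infty$ has a holomorphic extension $G$ with $\int_D|G|^2\le C\int_X|h|^2|d\Phi|^{-2}$, where $C$ is an absolute constant.

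\begin{lem}\label{bundle}
There is $\rho>0$ with the following property. Fix $j$ and $a\in b\D$, and write $F=F_j$, $W=D(a,\rho)$, $W^+=W\cap\D$ and $\Omega(W)=\Omega\cap F^{-1}(W)$. There exist a separable Hilbert space $\HH$, an antiholomorphic map $z\mapsto e_z$ from $\Omega(W)$ to $\HH$, and a smooth family $H(w)$, $w\in W$, of self-adjoint operators on $\HH$, such that the functions
$$
\hat\xi(z):=\langle\xi(F(z)),e_z\rangle,\qquad \xi\in L^2(W^+;\HH),
$$
satisfy the statements below, with constants independent of $a$.
\begin{enumerate}[label=(\roman*)]
\item $H(a)=I$, $\frac12I\le H\le2I$, each derivative of $H$ is bounded, and
$$
\int_{\Omega(W)}|\hat\xi|^2\,dV=\int_{W^+}\langle H\xi,\xi\rangle\,dA.
$$
\item In a chart, $|\partial_j^m\langle v,e_z\rangle|\le C\|v\|\,\delta_j(z)/\delta(z)$ for all $v\in\HH$ and $m\ge0$.
\item Every $h\in A^2(\Omega)$ equals $\hat\xi$ on $\Omega(W)$ for some holomorphic $\xi:W^+\to\HH$.
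\end{enumerate}
\end{lem}

\begin{proof}
The set $\Omega_j:=\{z\in\Omega^*:|F_i(z)|<1\text{ for }i\ne j\}$ is bounded and pseudoconvex, and it contains $\Omega$. Take $\rho<(r_0-1)/2$ so small that $j\in J$ for every chart that meets $F^{-1}(W)$. For $w\in W$, let $X_w:=\Omega_j\cap F^{-1}(w)$. Equip it with the measure $\sigma_w$ for which $dV=d\sigma_w\,dA(w)$; this is a constant multiple of $|dF|^{-2}$ times surface measure. Write $\|\cdot\|_w$ for the norm of $A^2(X_w)$ and $R_w$ for restriction to $X_w$.

In a chart with $j\in J$, write the coordinates as $(w_j,y)$. There $\Omega_j$ is the product of a planar domain and a set $Y$ that does not depend on $w_j$. Hence, for $G\in A^2(\Omega_j)$,
$$
\|G\|_w^2=\sum_Q\int_Y\big(\chi_Q\,|G|^2\,|\mathrm{Jac}|^2\big)(w,y)\,dV(y),
$$
where $\mathrm{Jac}$ is the Jacobian of the change of coordinates. On the support of $\chi_Q$, the function $G(\cdot,y)$ is holomorphic on a disc of fixed radius about $w$. Cauchy's estimates in this one variable show that $w\mapsto\|G\|_w^2$ is smooth on $W$, and that it and each of its derivatives are bounded by $C\|G\|_2^2$. If $R_aG=0$, this nonnegative function vanishes to second order at $a$, so
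\begin{equation}\label{vanish}
\|G\|_w\le C|w-a|\,\|G\|_2 .
\end{equation}

The Ohsawa--Takegoshi theorem, applied to $(F-w)/(2r_0)$, shows that the minimal extension operators $T_w:A^2(X_w)\to A^2(\Omega_j)$ are uniformly bounded. Set
$$
\HH:=A^2(X_a),\qquad H(w):=(R_wT_a)^*R_wT_a,\qquad \langle v,e_z\rangle:=(T_av)(z).
$$
By the preceding paragraph and polarization, $H$ is smooth in operator norm with bounded derivatives. Since $H(a)=I$, statement (i) holds once $\rho$ is small. Statement (ii) is Cauchy's estimate for $T_av$ on the polydisc obtained from $B(z)$ by taking a fixed radius in $w_j$.

To prove (iii), let $g\in A^2(X_w)$ and apply \eqref{vanish} to $G=T_wg-T_aR_aT_wg$. This gives
$$
\|g-R_wT_a(R_aT_wg)\|_w\le C|w-a|\,\|g\|_w .
$$
For small $\rho$, the operator $R_wT_a$ is therefore onto. By (i) it is invertible, with uniformly bounded inverse. If $h\in A^2(\Omega)$, then $\|h\|_w$ is locally bounded on $W^+$ by Cauchy's estimate in $w_j$. So $\xi(w):=(R_wT_a)^{-1}R_wh$ is locally bounded, and $h=\hat\xi$.

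Fix $w'\in W^+$. The function $h_1:=(h-T_a\xi(w'))/(F-w')$ is holomorphic on $\Omega$. It is square integrable, because in a chart the division takes place in the variable $w_j$ alone, on a disc about $w'$ that does not depend on $y$. The function $\xi_1$ associated with $h_1$ is locally bounded, and
$$
\xi(w)-\xi(w')=(w-w')\,\xi_1(w).
$$
Thus $\xi$ is continuous. As $h$ was arbitrary, $\xi_1$ is continuous too, and so $\xi$ is complex differentiable at $w'$.
\end{proof}

If $\eta\in C_c^\infty(W;\HH)$, we extend $\hat\eta$ by zero to $\Omega$. Since $e_z$ is antiholomorphic,
\begin{equation}\label{dhat}
\db\hat\eta=\widehat{\partial_{\bar w}\eta}\;d\bar F .
\end{equation}

We also record the kernels of the disc,
$$
k(w,\tau):=\frac1{\pi(1-w\bar\tau)^2},\qquad S(w,\tau):=\frac{1-|\tau|^2}{\pi(1-w\bar\tau)(w-\tau)}.
$$
The function $S(w,\cdot)$ vanishes on $b\D$, and for $\tau\ne w$,
\begin{equation}\label{Sk}
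\partial_{\bar\tau}S=k,\qquad |S|\le|w-\tau|^{-1},\qquad |k|\le|w-\tau|^{-2}.
\end{equation}
Stokes' theorem gives
\begin{equation}\label{disc}
g(w)=\int_\D k(w,\tau)g(\tau)\,dA(\tau)+\int_\D S(w,\tau)\,\partial_{\bar\tau}g(\tau)\,dA(\tau)
\end{equation}
for $g\in C^1(\bar\D)$. By dilation, the formula holds for all smooth $g$ with $g,\partial_{\bar\tau}g\in L^2(\D)$.

\section{Derivatives of the Bergman kernel}

Throughout this section $\partial_j$ acts on the variable $z$, and $A$ is defined by \eqref{A}.

\subsection{Estimates for a single face}

The first lemma is a scaled form of Kerzman's argument \cite{Ker72}, with the Dirichlet problem in the variable $w_j$ taking the place of the $\db$-Neumann problem.

\begin{lem}\label{decay}
Let $z$ lie in a chart, $j\in J$, $\zeta\in\Omega$ and $m\ge0$. Then
$$
\delta_j(z)^m\,|\partial_j^mK(z,\zeta)|\le\frac{C}{\delta(z)\delta(\zeta)}\left(\frac{\delta_j(z)}{d_j}\right)^{m+1}.
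$$
\end{lem}

\begin{proof}
Put $a=F_j(z)/|F_j(z)|$ and $r=c\,d_j$, with $c$ small. If $\delta_j(z)>r$, the lemma follows from \eqref{mean}. So assume $|F_j(z)-a|=\delta_j(z)\le r$. For $\zeta'\in B(\zeta)$ we have $|F_j(\zeta')-a|\ge d_j(z,\zeta')-r>4r$, and we may also assume $8r<\rho$. We claim that every $\varphi\in L^2(\Omega)$ supported in $B(\zeta)$ satisfies
\begin{equation}\label{claim}
|\partial_j^m\PP\varphi(z)|\le C\,r^{-m-1}\frac{\delta_j(z)}{\delta(z)}\|\varphi\|_2 .
\end{equation}
By duality, \eqref{claim} bounds the norm of $\partial_j^mK(z,\cdot)$ in $L^2(B(\zeta))$, and the lemma then follows from \eqref{mean}.

Normalize $\|\varphi\|_2=1$, and use Lemma \ref{bundle} to write $\PP\varphi=\hat\xi$ on $\Omega(W)$. For $\psi\in C_c^\infty(W;\HH)$, the form $\hat\psi\,d\bar F$ is closed on $\Omega$ by \eqref{dhat}. By H\"ormander's theorem it equals $\db G$ with $\|G\|_2\le C\|\psi\|_{L^2(W^+)}$. The number $\langle G,\PP\varphi-\varphi\rangle$ does not depend on the choice of $G\in L^2(\Omega)$, so it is a bounded linear functional of $\psi$. Hence there is $v\in L^2(W;\HH)$, vanishing outside $W^+$, with $\|v\|_2\le C$ and
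$$
\int_W\langle\psi,v\rangle\,dA=\langle G,\PP\varphi-\varphi\rangle .
$$
Choose $\psi=\partial_{\bar w}\eta$ and $G=\hat\eta$, where $\eta\in C_c^\infty(W;\HH)$. This shows that $\partial_wv$, taken as a distribution on the whole disc $W$, lies in $L^2$ with norm at most $C$. Since $\varphi$ vanishes on $F^{-1}(D(a,4r))$, it also shows that
\begin{equation}\label{vxi}
\partial_wv=-H\xi\quad\text{on } D(a,4r)\cap\D .
\end{equation}
Plancherel's theorem, applied to $v$ times a cutoff function, gives $\|\nabla v\|_{L^2(D(a,\rho/2))}\le C$. As $v=0$ outside $\D$, its trace on $b\D$ is zero, and Poincar\'e's inequality gives $\|v\|_{L^2(D(a,4r))}\le Cr$. Because $\xi$ is holomorphic, \eqref{vxi} implies
$$
\tfrac14\Delta v=(\partial_{\bar w}H)H^{-1}\,\partial_wv\quad\text{on }D(a,4r)\cap\D .
$$

Now rescale $D(a,4r)$ to the disc of radius $4$. The rescaled $v$ has bounded $W^{1,2}$ norm, and the boundary arc and the coefficient on the right are smooth uniformly in $r$ and $a$. The local $W^{k,2}$ estimates for the Dirichlet problem for $\Delta$ (see \cite[\S8.4]{GT}) hold for $\HH$-valued functions: apply them to the coordinates in an orthonormal basis and sum the squares. The right side of the equation has order one, so iteration bounds all Sobolev norms of $v$ on a smaller disc intersected with the domain. By the Sobolev embedding, and after undoing the scaling,
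$$
\|\nabla^kv(w)\|\le Cr^{-k},\qquad w\in D(a,2r)\cap\D,\quad k\ge0 .
$$
Then \eqref{vxi} gives $\|\xi^{(k)}(w)\|\le Cr^{-k-1}$ on the same set. The claim \eqref{claim} follows from Lemma \ref{bundle}(ii) and the Leibniz rule.
\end{proof}

The second lemma identifies the leading singularity on one face by comparison with a model kernel, in the manner of \cite[\S3.5]{Hor}.

\begin{lem}\label{lead}
Let $z$ lie in a chart, $j\in J$ and $\zeta\in\Omega$. Then
$$
\delta_j(z)\,|\partial_jA(z,\zeta)|\le C\,d_j^{1/2}\prod_{i=1}^N\frac{d_i^2}{\delta_i(z)\delta_i(\zeta)}.
$$
\end{lem}

\begin{proof}
By \eqref{mean} we may assume that $d_j$ is small. Put $w'=F_j(\zeta)$, $a=w'/|w'|$ and $\lambda=\delta_j(\zeta)/\delta(\zeta)$, and apply Lemma \ref{bundle}. Thus $\|e_\zeta\|\le C\lambda$. Let $\chi\in C_c^\infty(W)$ be real and equal to $1$ on $D(a,\rho/2)$, and set $\kappa(w):=\chi(w)k(w,w')e_\zeta$. We first show that
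\begin{equation}\label{model}
\|K(\cdot,\zeta)-\hat\kappa\|_{L^2(\Omega)}\le C\lambda\,\delta_j(\zeta)^{-1/2}.
\end{equation}

If $h\in A^2(\Omega)$ and $h=\hat\xi$ on $\Omega(W)$, then
$$
\langle h,\hat\kappa\rangle=\int_{W^+}k(w',w)\chi(w)\langle H(w)\xi(w),e_\zeta\rangle\,dA(w).
$$
We have $\|H(w)-I\|\le C|w-a|\le C|1-w'\bar w|$ and $\int_\D|1-w'\bar w|^{-2}dA\le C/\delta_j(\zeta)$. So replacing $H$ by $I$ changes the integral by at most $C\lambda\,\delta_j(\zeta)^{-1/2}\|h\|_2$. After this replacement, \eqref{disc} with $g=\chi\langle\xi,e_\zeta\rangle$ shows that the integral differs from $\langle\xi(w'),e_\zeta\rangle=h(\zeta)$ by at most $C\lambda\|h\|_2$. It follows that
$$
\|\PP\hat\kappa-K(\cdot,\zeta)\|_2\le C\lambda\,\delta_j(\zeta)^{-1/2}.
$$
On the other hand, \eqref{dhat} and H\"ormander's theorem give $\|\hat\kappa-\PP\hat\kappa\|_2\le C\|\db\hat\kappa\|_2\le C\lambda$. This proves \eqref{model}.

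Since $d_j$ is small, $\chi\circ F_j=1$ on $B(z)$. There $K(\cdot,\zeta)-\hat\kappa$ is holomorphic, and
$$
(1-F_j\bar w')^2K(\cdot,\zeta)=\pi^{-1}\langle e_\zeta,e_{(\cdot)}\rangle+(1-F_j\bar w')^2\big(K(\cdot,\zeta)-\hat\kappa\big).
$$
Apply $\delta_j\partial_j$ at $z$. Estimating the first term by Lemma \ref{bundle}(ii), and the second by \eqref{model} and \eqref{mean}, we obtain the bound
$$
C\,\frac{\delta_j(z)^2\delta_j(\zeta)+d_j^2\,\delta_j(\zeta)^{1/2}}{\delta(z)\delta(\zeta)}\le\frac{C\,d_j^{5/2}}{\delta(z)\delta(\zeta)}.
$$
It remains to multiply by the factors $(1-F_i(z)\overline{F_i(\zeta)})^2$, $i\ne j$. Those with $i\in J$ are annihilated by $\partial_j$. Those with $i\notin J$ have bounded logarithmic derivatives, so differentiating them contributes at most $C\delta_j(z)|A|$. By \eqref{mean} and $\delta_j(z)\le d_j$, this term also obeys the stated bound.
\end{proof}

\subsection{Estimates for all faces at once}

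Let $z$ and $\zeta$ lie in charts with index sets $J$ and $J'$, and let $I$ be the disjoint union of $J$ and $J'$. Thus $|I|\le2n$. If $\iota\in I$ comes from $j\in J$, write $\partial_\iota=\partial_j$ and $\delta_\iota=\delta_j(z)$. If $\iota$ comes from $j\in J'$, let $\partial_\iota$ be the derivative in $\overline{w_j(\zeta)}$, and let $\delta_\iota=\delta_j(\zeta)$. In both cases put $d_\iota=d_j(z,\zeta)$.

For $t=(t_\iota)\in[0,c]^I$, let $(z^t,\zeta^t)$ be the pair obtained by multiplying the coordinate with index $\iota$ by $1-t_\iota$, for each $\iota$. Recall that $|1-\sigma x|$ is comparable to $|1-x|+1-\sigma$ when $|x|\le1$ and $0\le\sigma\le1$. It follows that at the pair $(z^t,\zeta^t)$:
\begin{enumerate}[label=(\alph*)]
\item the quantity $\delta_\iota$ becomes comparable to $s_\iota:=\delta_\iota+t_\iota$;
\item the quantity $d_j$ becomes comparable to $d_j(z,\zeta)$ plus the sum of those $t_\iota$ for which $\iota$ comes from $j$.
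\end{enumerate}
In (b), both sides are comparable to $1$ unless $j\in J\cap J'$.

\begin{pro}\label{product}
For every multi-index $\gamma=(\gamma_\iota)_{\iota\in I}$,
\begin{equation}\label{Kder}
|\partial^\gamma K(z,\zeta)|\le C\prod_{\iota\in I}d_\iota^{-1-\gamma_\iota}.
\end{equation}
In particular,
\begin{equation}\label{Ader}
|A(z,\zeta)|\le C,\qquad |\partial_\iota A(z,\zeta)|\le C/d_\iota .
\end{equation}
\end{pro}

\begin{proof}
If $I$ is empty, this is \eqref{mean}. Otherwise let $M=|\gamma|+2$ and $m=2nM$. Choose $\beta\in C_c^\infty([0,c))$ equal to $1$ near $0$, and set
$$
\Psi(t):=(\partial^\gamma K)(z^t,\zeta^t)\prod_{\iota\in I}\beta(t_\iota),\qquad \mathcal D:=\prod_{\iota\in I}\frac{\partial^m}{\partial t_\iota^m}.
$$
We assert that for each single $\iota_0\in I$,
\begin{equation}\label{one}
|\mathcal D\Psi(t)|\le C\left(\frac{s_{\iota_0}}{d_{\iota_0}+t_{\iota_0}}\right)^{m+1}\prod_{\iota\in I}s_\iota^{-m-1-\gamma_\iota}.
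\end{equation}
Expand $\mathcal D\Psi$ by the Leibniz rule. If all $m$ derivatives in $t_{\iota_0}$ fall on $K$, use Lemma \ref{decay} for these derivatives and Cauchy's estimates for the remaining ones. When $\iota_0$ comes from $J'$, the lemma applies by the Hermitian symmetry of $K$. If some derivative in $t_{\iota_0}$ falls on $\beta$, then $t_{\iota_0}$ is bounded below. The ratio in \eqref{one} is then bounded below as well, and \eqref{mean} with Cauchy's estimates suffices. This proves \eqref{one}.

Each ratio in \eqref{one} is at most $1$, and $(m+1)/|I|\ge M$. Taking the geometric mean over $\iota_0$, and using $s_\iota\ge t_\iota$, we get
$$
|\mathcal D\Psi(t)|\le C\prod_{\iota\in I}\frac{t_\iota^{\,M-m-1-\gamma_\iota}}{(d_\iota+t_\iota)^M}.
$$
Taylor's formula in each variable now yields
$$
|\Psi(0)|\le\int|\mathcal D\Psi(t)|\prod_{\iota\in I}t_\iota^{m-1}\,dt\le C\prod_{\iota\in I}\int_0^\infty\frac{t^{M-2-\gamma_\iota}}{(d_\iota+t)^M}\,dt\le C\prod_{\iota\in I}d_\iota^{-1-\gamma_\iota},
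$$
which is \eqref{Kder}. Each $j$ gives rise to at most two indices $\iota$, so \eqref{Ader} follows from \eqref{A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
We first prove that in a chart, for $j\in J$ and all $\zeta\in\Omega$,
\begin{equation}\label{HL}
\delta_j(z)\,|\partial_jA(z,\zeta)|\le C\theta,\qquad\text{where }\theta:=\delta_j(z)^\alpha .
\end{equation}
By \eqref{Ader} we may assume that $\theta$ is small and that $d_j<\delta_j(z)/\theta$. Let $t_\iota=0$ for the index $\iota$ of the coordinate $w_j(z)$, and let $t_\iota=\theta d_\iota$ for all other $\iota\in I$.

Along the path $\sigma\mapsto(z^{\sigma t},\zeta^{\sigma t})$, $0\le\sigma\le1$, the coordinate $w_j(z)$ is fixed. By (b), every $d_i$ stays comparable to its initial value. From \eqref{Ader} and Cauchy's estimate, $\delta_j(z)|\partial_j\partial_\iota A|\le C/d_\iota$ on this path. Therefore
$$
\delta_j(z)\,\big|\partial_jA(z,\zeta)-\partial_jA(z^t,\zeta^t)\big|\le C\sum_{\iota\in I}t_\iota/d_\iota\le C\theta .
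$$
At the endpoint we have $s_\iota\ge\theta d_\iota$ for every $\iota\in I$. Hence Lemma \ref{lead} gives
$$
\delta_j(z)\,|\partial_jA(z^t,\zeta^t)|\le C\,d_j^{1/2}\,\theta^{-2n}\le C\,\delta_j(z)^{1/2}\,\theta^{-2n-1/2}=C\theta,
$$
where the last equality is the definition of $\alpha$. This proves \eqref{HL}.

Thus $|\partial_jA|\le C(1-|w_j|)^{\alpha-1}$. Two values of $w_j$ at small distance $\epsilon$ can be joined by moving radially inward by $\epsilon$, then across, and then outward. Integration along this path shows that $A$ is $\alpha$-H\"older in $w_j$, uniformly in all other variables. The derivatives of $A$ in the $x$ variables are bounded, by \eqref{Ader} and Cauchy's estimates. So $A(\cdot,\zeta)$ is $\alpha$-H\"older on $\Omega$, uniformly in $\zeta$. Since $A(\zeta,z)=\overline{A(z,\zeta)}$, the function $A$ is $\alpha$-H\"older on $\Omega\times\Omega$ and extends to the closure.

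Finally, fix $\zeta\in\Omega$ and let $h=\prod_j(1-F_j\overline{F_j(\zeta)})^{-2}$. Integrating in each chart gives $\|h\|_2^2\le C\delta(\zeta)^{-2}$, while $h(\zeta)\ge c\,\delta(\zeta)^{-2}$. Hence $K(\zeta,\zeta)\ge|h(\zeta)|^2/\|h\|_2^2\ge c\,\delta(\zeta)^{-2}$, which means that $A(\zeta,\zeta)\ge c$.
\end{proof}

\section{Proof of the main theorem}

\subsection{A decomposition of the Bergman kernel of the disc}

For $w\in\D$, let $L(w)$ be the least integer $L$ with $2^{3-L}\le1-|w|$. For $\tau\in\D$ and $l=0,1,2,\dots$, define
$$
m_l(w,\tau):=4^l\,\mathbf 1_{\{l<L(w),\ |\tau-w|\le2^{2-l}\}},\qquad
m_*(w,\tau):=4^{L(w)}\,\mathbf 1_{\{|\tau-w|\le2^{2-L(w)}\}}.
$$
On the support of $m_*$, the numbers $1-|w|$ and $1-|\tau|$ are comparable. Therefore, uniformly in $l\in\Lambda:=\{*,0,1,2,\dots\}$,
\begin{equation}\label{m}
\int_\D m_l\,dA(\tau)\le C,\qquad\int_\D m_l\,dA(w)\le C,\qquad m_l\le\frac{C}{(1-|w|)^2}.
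\end{equation}

\begin{lem}\label{split}
There are kernels $\nu_l$, $l\in\Lambda$, such that $k=\sum_{l\in\Lambda}\nu_l$ and $|\nu_l|\le Cm_l$. Moreover, if $l\ne*$, $b\in C^\alpha(\bar\D)$ and $g,\partial_{\bar\tau}g\in L^1(\D)$, then
$$
\left|\int_\D\nu_l(w,\cdot)\,b\,g\,dA\right|\le C\,2^{-\alpha l}\,\|b\|_{C^\alpha}\int_\D m_l(w,\cdot)\big(|g|+|\partial_{\bar\tau}g|\big)\,dA .
$$
\end{lem}

\begin{proof}
Let $\beta$ be smooth, equal to $1$ on $[0,2]$ and equal to $0$ on $[4,\infty)$. Put $\beta_l(\tau)=\beta(2^l|\tau-w|)$, so that $\beta_0=1$ on $\D$. With $L=L(w)$, set
$$
\nu_*:=\beta_Lk+S\,\partial_{\bar\tau}\beta_L,\qquad \nu_l:=\partial_{\bar\tau}\big((\beta_l-\beta_{l+1})S\big)\quad\text{for }0\le l<L,
$$
and $\nu_l:=0$ for $l\ge L$. By \eqref{Sk} the sum telescopes to $k$. The function $\beta_l-\beta_{l+1}$ is supported where $2^{-l}\le|\tau-w|\le2^{2-l}$. So \eqref{Sk} and $|k|\le(1-|w|)^{-2}$ give $|\nu_l|\le Cm_l$ for all $l\in\Lambda$.

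For the last assertion write $b=(b-b(w))+b(w)$. The first part is at most $C2^{-\alpha l}\|b\|_{C^\alpha}$ on the support of $\nu_l$. For the second part, note that $(\beta_l-\beta_{l+1})S$ is smooth on $\bar\D$, vanishes on $b\D$, and is bounded by $C2^{-l}m_l$ when $l<L$. One integration by parts completes the proof.
\end{proof}

\subsection{Estimate for the canonical solution}

\begin{pro}\label{graph}
Let $1\le p\le\infty$. If $u$ and $\db u$ belong to $L^p(\Omega)$, then
$$
\|\PP u\|_p\le C\big(\|u\|_p+\|\db u\|_p\big),
$$
with $C$ independent of $p$.
\end{pro}

\begin{proof}
It suffices to estimate $\PP(\chi_Qu)$ for one chart $Q$ with index set $J$. Write the coordinates of $\zeta\in Q$ as $(\tau,x)$, where $\tau_j=F_j(\zeta)$. Choose $\chi'\in C_c^\infty(Q)$ equal to $1$ on the support of $\chi_Q$. Put $g:=\chi_Qu$ and, for $z\in\Omega$,
$$
b_z(\zeta):=\pi^{|J|}\,\chi'(\zeta)\,|\mathrm{Jac}(\zeta)|^2\,A(z,\zeta)\prod_{i\notin J}\big(1-F_i(z)\overline{F_i(\zeta)}\big)^{-2}.
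$$
Extend both functions by zero to $\D^{J}\times\C^{n-|J|}$. By Theorem \ref{kernel}, $\|b_z\|_{C^\alpha}\le C$ uniformly in $z$, and
$$
\PP(\chi_Qu)(z)=\int b_z\,g\,\prod_{j\in J}k(F_j(z),\tau_j)\,dV(\tau,x).
$$

Expand each factor by Lemma \ref{split}. The terms are indexed by $l=(l_j)\in\Lambda^J$, and for fixed $z$ only finitely many are nonzero. Let $|l|$ be the largest numerical entry of $l$, with $|l|=0$ if there is none. In each term that has a numerical entry, integrate first in a variable $\tau_j$ with $l_j=|l|$. The last assertion of Lemma \ref{split} applies on almost every such slice. Bound all other factors by $Cm_{l_j}$. We obtain
$$
|\PP(\chi_Qu)(z)|\le C\sum_{l\in\Lambda^J}2^{-\alpha|l|}\int_{Q\cap\Omega}M_l(z,\zeta)\big(|u|+|\db u|\big)(\zeta)\,dV(\zeta),
$$
where $M_l(z,\zeta):=\prod_{j\in J}m_{l_j}(F_j(z),F_j(\zeta))$.

The first bound in \eqref{m} gives $\int_{Q\cap\Omega}M_l\,dV(\zeta)\le C$. To integrate in $z$, let $z$ range over a chart with index set $J'$. The factors with $j\notin J'$ are bounded, by the third bound in \eqref{m}. Those with $j\in J'$ depend on distinct coordinates, so the second bound applies to each of them. Thus $\int_\Omega M_l\,dV(z)\le C$. By Schur's test the kernels $M_l$ define operators on $L^p$ whose norms are bounded independently of $l$ and $p$. Since $\sum_{l\in\Lambda^J}2^{-\alpha|l|}<\infty$, the proposition follows.
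\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{kernel}, $K(z,\cdot)$ is bounded for each $z\in\Omega$. By Proposition \ref{exist}, $A^2(\Omega)$ is dense in $A^1(\Omega)$. Hence $\PP h=h$ for all $h\in A^1(\Omega)$, and this gives uniqueness.

Proposition \ref{exist} also provides $u_0\in L^p(\Omega)$ with $\db u_0=f$. By Proposition \ref{graph}, $\PP u_0$ belongs to $A^p(\Omega)$. So $u:=u_0-\PP u_0$ lies in $L^p(\Omega)$, and it satisfies $\db u=f$ and $\PP u=0$. These two conditions pass to limits in $L^p$. The linear map $f\mapsto u$, defined on the Banach space of closed forms in $L^p(\Omega)$, therefore has a closed graph and is bounded.
\end{proof}

For $1<p<\infty$, the term $\|\db u\|_p$ in Proposition \ref{graph} can be dropped.

\begin{cor}\label{Lp}
On a nondegenerate analytic polyhedron, the integral operator with kernel $|K(z,\zeta)|$ is bounded on $L^p(\Omega)$ for $1<p<\infty$. In particular, so is the Bergman projection.
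\end{cor}

\begin{proof}
For $0<s<1$ one has $\int_\D|1-w\bar\tau|^{-2}(1-|\tau|)^{-s}dA(\tau)\le C_s(1-|w|)^{-s}$; see \cite{FR}. Applying this in each chart and using Theorem \ref{kernel}, we get
$$
\int_\Omega|K(z,\zeta)|\,\delta(\zeta)^{-s}\,dV(\zeta)\le C_s\,\delta(z)^{-s}.
$$
Since $|K|$ is symmetric, Schur's test applies with the function $\delta^{-\epsilon}$ for small $\epsilon>0$.
\end{proof}

\appendix

\section{Existence of solutions in $L^p$}\label{App}

Results of this kind for polyhedra are classical \cite{Hen, SH}. We include a proof in order to cover data with no regularity. It uses Oka's embedding in a polydisc and a standard argument with free resolutions (compare Douady \cite{Dou}). The local input is the following theorem: \emph{on a product of bounded planar domains with $C^2$ boundaries, every closed $(0,1)$ form in $L^p$, $1\le p\le\infty$, is $\db$ of a function in $L^p$.} It is due to Dong, Pan and Zhang \cite{DPZ} and Yuan \cite{Yuan}.

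\begin{pro}\label{exist}
Let $\Omega$ be a nondegenerate analytic polyhedron and let $1\le p\le\infty$. Every closed $(0,1)$ form $f\in L^p(\Omega)$ equals $\db u_0$ for some $u_0\in L^p(\Omega)$. Moreover, $A^2(\Omega)$ is dense in $A^1(\Omega)$.
\end{pro}

\begin{proof}
Let $N'=N+n$, and choose $R$ with $|z|<R/2$ on $\Omega^*$. The map $z\mapsto(F_1,\dots,F_N,z/R)$ embeds $\Omega^*$ as a closed submanifold $M$ of $r_0\D^{N'}$. It identifies $\Omega$ with $M\cap\D^{N'}$ and $\bar\Omega$ with $M\cap X$, where $X:=\bar\D^{N'}$. Let $\BB$ be the sheaf on $X$ whose sections over a relatively open set $V$ are the holomorphic functions on $V\cap\D^{N'}$ that lie in $L^p(E\cap\D^{N'})$ for every compact $E\subset V$. Define $\BB_\Omega$ on $\bar\Omega$ in the same way, and extend it by zero to $X$.

\medskip

We first show that $H^q(X,\BB)=0$ for $q\ge1$. Consider forms whose coefficients have all their antiholomorphic derivatives, of every order, in $L^p$. On a product of bounded planar open sets, the Cauchy transform in one variable is bounded on $L^p$. It is a right inverse of the antiholomorphic derivative in that variable and commutes with the other antiholomorphic derivatives, so it preserves this class. The Dolbeault--Grothendieck induction therefore solves $\db$ within the class, in every positive degree and without shrinking the product (cf. \cite{NW}). The sheaves on $X$ of forms that belong locally to this class thus form a fine resolution of $\BB$, and their global sections are exact in positive degrees. This proves the assertion.

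\medskip

Next, fix a point of $\bar\Omega$, and let $J$ be the set of indices with $|F_j|=1$ there. By nondegeneracy there are local coordinates $((Z_j)_{j\in J},x,y)$ on $\C^{N'}$, where the $Z_j$ are among the standard coordinates, in which $M=\{y=0\}$. The polydisc is given locally by $|Z_j|<1$, $j\in J$, with no restriction on $x$ or $y$. For a germ $h$ of $\BB$, Cauchy's formula in $y_i$ shows that $h|_{y_i=0}$ and $(h-h|_{y_i=0})/y_i$ are again germs of $\BB$. Hence the $y_i$ form a regular sequence on the stalk of $\BB$, and the quotient by them is the stalk of $\BB_\Omega$. By the Koszul complex,
$$
\OO_M\otimes_\OO\BB=\BB_\Omega,\qquad \operatorname{Tor}^\OO_i(\OO_M,\BB)=0\quad\text{for }i\ge1.
$$

Cartan's Theorem A gives an exact sequence $\cdots\to\OO^{k_2}\to\OO^{k_1}\to\OO\to\OO_M\to0$ over $X$. By the vanishing of Tor, the sequence
$$
\cdots\to\BB^{k_2}\to\BB^{k_1}\to\BB\to\BB_\Omega\to0
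$$
is exact as well. Let $\mathcal Z_0\subset\BB$ and $\mathcal Z_i\subset\BB^{k_i}$ be its kernels. Since $\BB$ is acyclic, $H^q(X,\mathcal Z_0)\cong H^{q+i}(X,\mathcal Z_i)$ for $q\ge1$. The right side vanishes when $i\ge 2N'$, because $X$ has dimension $2N'$. Consequently $H^1(\bar\Omega,\BB_\Omega)=0$, and the restriction map $A^p(\D^{N'})\to A^p(\Omega)$ is onto. This map is bounded by the closed graph theorem. Polynomials are dense in $A^1(\D^{N'})$, so the case $p=1$ gives the density statement.

\medskip

Finally, every point of $\bar\Omega$ has a neighborhood $V$ such that, in a chart, $V\cap\Omega$ lies in a product of smoothly bounded planar domains contained in $\Omega$. Such a product is obtained by rounding the corners of the factors of $Q\cap\Omega$. The theorem quoted above gives $u_V\in L^p(V\cap\Omega)$ with $\db u_V=f$. The differences $u_V-u_{V'}$ form a cocycle with values in $\BB_\Omega$. After refining the cover, $u_V-u_{V'}=h_V-h_{V'}$ for some sections $h_V$ of $\BB_\Omega$. The functions $u_V-h_V$ then fit together to a solution $u_0$, which lies in $L^p(\Omega)$ because $\bar\Omega$ is compact.
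\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Be09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. {\bf 169} (2009), 531--560.

\bibitem{Ber} J. Bertrams, \emph{Randregularit\"at von L\"osungen der $\db$-Gleichung auf dem Polyzylinder und zweidimensionalen analytischen Polyedern}, Bonner Math. Schriften {\bf 176} (1986).

\bibitem{Dem} J.-P. Demailly, \emph{On the Ohsawa--Takegoshi--Manivel $L^2$ extension theorem}, Complex Analysis and Geometry (Paris, 1997), Progr. Math. 188, Birkh\"auser, Basel, 2000, 47--82.

\bibitem{DPZ} R. X. Dong, Y. Pan and Y. Zhang, \emph{Uniform estimates for the canonical solution to the $\db$-equation on product domains}, arXiv preprint, 2020.

\bibitem{Dou} A. Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier {\bf 16} (1966), 1--95.

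\bibitem{Du} Y.-H. Du, \emph{Failure of bounded $\db$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.

\bibitem{FP} M. Fassina and Y. Pan, \emph{Supnorm estimates for $\db$ on product domains in $\C^n$}, Acta Math. Sin. {\bf 40} (2024), 2307--2323.

\bibitem{Fef} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. {\bf 26} (1974), 1--65.

\bibitem{FR} F. Forelli and W. Rudin, \emph{Projections on spaces of holomorphic functions in balls}, Indiana Univ. Math. J. {\bf 24} (1974), 593--602.

\bibitem{Fru} I. D. Frumin, \emph{An estimate for the solution of a $\db$-equation in analytic polyhedra in general position}, Russian Math. Surveys {\bf 37} (1982), no. 4, 113--114.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, Berlin, 2001.

\bibitem{GS} P. C. Greiner and E. M. Stein, \emph{Estimates for the $\db$-Neumann Problem}, Princeton University Press, Princeton, 1977.

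\bibitem{Hen} G. M. Henkin, \emph{A uniform estimate for the solution of the $\db$-problem in a Weil region} (Russian), Uspekhi Mat. Nauk {\bf 26} (1971), no. 3, 211--212.

\bibitem{Hor} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. {\bf 113} (1965), 89--152.

\bibitem{Ker71} N. Kerzman, \emph{H\"older and $L^p$ estimates for solutions of $\db u=f$ in strongly pseudoconvex domains}, Comm. Pure Appl. Math. {\bf 24} (1971), 301--379.

\bibitem{Ker72} N. Kerzman, \emph{The Bergman kernel function. Differentiability at the boundary}, Math. Ann. {\bf 195} (1972), 149--158.

\bibitem{Lan} M. Landucci, \emph{On the projection of $L^2(D)$ into $H(D)$}, Duke Math. J. {\bf 42} (1975), 231--237.

\bibitem{Li} S.-Y. Li, \emph{Solving the Kerzman's problem on the sup-norm estimate for $\db$ on product domains}, Trans. Amer. Math. Soc. {\bf 377} (2024), 6725--6750.

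\bibitem{LR} I. Lieb and R. M. Range, \emph{Integral representations and estimates in the theory of the $\db$-Neumann problem}, Ann. of Math. {\bf 123} (1986), 265--301.

\bibitem{NW} A. Nijenhuis and W. B. Woolf, \emph{Some integration problems in almost-complex and complex manifolds}, Ann. of Math. {\bf 77} (1963), 424--489.

\bibitem{OT} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. {\bf 195} (1987), 197--204.

\bibitem{SH} A. G. Sergeev and G. M. Henkin, \emph{Uniform estimates for solutions of the $\db$-equation in pseudoconvex polyhedra}, Math. USSR-Sb. {\bf 40} (1981), 469--507.

\bibitem{Sib} N. Sibony, \emph{Un exemple de domaine pseudoconvexe r\'egulier o\`u l'\'equation $\db u=f$ n'admet pas de solution born\'ee pour $f$ born\'ee}, Invent. Math. {\bf 62} (1980), 235--242.

\bibitem{Yuan} Y. Yuan, \emph{Uniform estimates of the Cauchy--Riemann equation on product domains}, arXiv:2207.02592.

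\end{thebibliography}

\end{document}
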